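\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\let\epsilon=\varepsilon

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{defi}[prop]{Definition}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{corr}[prop]{Corollary}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\W}{\mathcal W}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\An}{\mathcal A_{d_s,d_c,d_u}}

\title{Dynamically incoherent Anosov diffeomorphisms on tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every $d\geq 4$, we construct Anosov diffeomorphisms of $\T^d$ which are absolutely partially hyperbolic and not dynamically coherent. This disproves an expectation of Gogolev and Shi and answers a question of Fisher, Potrie and Sambarino. The examples are smooth, volume preserving and $C^1$-robust. Their center bundle has no integral manifold and their unstable entropy exceeds the homological growth. Moreover, we determine when an absolutely dominated splitting of the unstable bundle passes to the linear part. It always does if the weak bundle is a line. If the weak bundle has dimension at least two, the splitting occurs in the isotopy class of all large powers of any hyperbolic automorphism with the same stable dimension.
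\end{abstract}
\maketitle

\section{Introduction}
\subsection{Anosov diffeomorphisms with an expanding center}
Let $d_s,d_c,d_u$ be positive integers with sum $d$. We write $\An$ for the set of $C^1$ diffeomorphisms $f$ of $\T^d$ preserving a continuous splitting $T(\T^d)=E_s\oplus E_c\oplus E_u$, with $\dim E_\bullet=d_\bullet$, such that for all $n\geq 0$ and all unit vectors $v_\bullet\in E_\bullet$,
\begin{equation}
\label{eq:def}
|df^nv_s|\leq C\nu^{-n},\qquad C^{-1}\nu^n\leq |df^nv_c|\leq C\nu_c^n,\qquad C^{-1}\nu_u^n\leq |df^nv_u|,
\end{equation}
where $C\geq 1$ and $1<\nu\leq \nu_c<\nu_u$ are constants. Such an $f$ is \emph{Anosov}, with unstable bundle $E_{cu}:=E_c\oplus E_u$. It is also \emph{absolutely partially hyperbolic}, with center bundle $E_c$. It is \emph{dynamically coherent} if $E_{cs}:=E_s\oplus E_c$ is tangent to an invariant foliation.

By the Franks--Manning theorem, $f$ is topologically conjugate to its \emph{linear part} $A\in \mathrm{GL}_d(\Z)$, which is a hyperbolic matrix with stable space of dimension $d_s$. For any such matrix, we list the moduli of the unstable eigenvalues, with multiplicity, as
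$$\lambda_1\geq \lambda_2\geq \dots\geq \lambda_{d_u+d_c}>1.$$
Thus $A\in \An$ if and only if $\lambda_{d_u}>\lambda_{d_u+1}$. The conjugacy matches the stable and unstable foliations of $f$ with those of $A$, but it gives no direct information on $E_c$ and $E_u$. This leaves two questions. Is $f$ dynamically coherent? Does $A$ belong to $\An$?

\subsection{Dynamical coherence}
Gogolev and Shi \cite[Theorem 1.1]{GS} proved that both answers are positive if $E_s\oplus E_u$ is integrable.\footnote{They split the stable bundle, which amounts to replacing $f$ by $f^{-1}$.} In the remark following their theorem, they write that one could expect dynamical coherence without this hypothesis, and that it is only known in dimension three. We show that it fails in all higher dimensions. Below, $\W^u$ is the foliation tangent to $E_u$ and $h^u_{\mathrm{top}}$ is the unstable topological entropy, see \S\ref{secfol}.

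\begin{theo}[Incoherent Anosov diffeomorphisms]
\label{theo1}
Let $d_s,d_u\geq 1$, $d_c\geq 2$ and $\kappa\geq 1$. There is $\Lambda>1$ with the following property. Let $A\in \mathrm{GL}_d(\Z)$ be hyperbolic, with stable space of dimension $d_s$, and suppose that
\begin{equation}
\label{eq:hyp}
\lambda_{d_u}\leq \kappa\,\lambda_{d_u+1},\qquad \lambda_{d_u+d_c}\geq \Lambda.
\end{equation}
Then $A$ is isotopic to a smooth volume preserving diffeomorphism which has a $C^1$-neighborhood $\mathcal U\subset \An$ such that, for every $f\in \mathcal U$:
\begin{enumerate}
\item no $C^1$ submanifold of dimension $d_c$ $($resp. $d_s+d_c)$, however small, is everywhere tangent to $E_c$ $($resp. $E_{cs})$; in particular $f$ is not dynamically coherent;
\item the foliation $\W^u$ is not quasi-isometric;
\item one has $h^u_{\mathrm{top}}(f)\geq \ln 2+\ln(\lambda_1\cdots\lambda_{d_u})$.
\end{enumerate}
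\end{theo}

The smallest case is $(d_s,d_c,d_u)=(1,2,1)$, on $\T^4$. The condition $d_c\geq 2$ is needed for (1), because a continuous line field has integral curves.

Fisher, Potrie and Sambarino \cite{FPS} considered the partially hyperbolic diffeomorphisms isotopic to a hyperbolic automorphism $A$ which has a splitting of the same dimensions. They proved dynamical coherence on each connected component containing a coherent and \emph{center-fibered} map, such as $A$ itself \cite[Theorem A]{FPS}. They asked whether all components are of this kind \cite[Question 1]{FPS}. Since \eqref{eq:hyp} allows $\lambda_{d_u}>\lambda_{d_u+1}$, the answer is negative, even among Anosov maps.

\begin{corr}
\label{cor1}
For all $d_s,d_u\geq 1$ and $d_c\geq 2$, there is $A\in \mathrm{SL}_d(\Z)\cap \An$ whose isotopy class contains a non-empty $C^1$-open set of dynamically incoherent elements of $\An$.
\end{corr}

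\subsection{Splittings of the linear part}
The answer to the second question depends only on the dimension of the center.

\begin{theo}[Linear part]
\label{theo2}
Let $A\in \mathrm{GL}_d(\Z)$ be hyperbolic, with stable space of dimension $d_s$.
\begin{enumerate}
\item If $d_c\geq 2$, then for every large $n$, the automorphism $A^n$ is isotopic to a smooth volume preserving element of $\An$.
\item If $d_c=1$ and $A$ is the linear part of an element of $\An$, then $A\in \An$.
\end{enumerate}
Hence some positive power of $A$ is homotopic to an element of $\An$ if and only if $d_c\geq 2$ or $\lambda_{d_u}>\lambda_{d_u+1}$.
\end{theo}

For instance, an Anosov diffeomorphism of $\T^4$ can have a one dimensional strong unstable bundle although the leading eigenvalues of its linear part are not real. We do not know whether the power can be removed in (1), and our proof of (2) uses that the domination in \eqref{eq:def} is absolute.

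\subsection{Comparison with existing results}
\subsubsection{Positive results}
Brin \cite{Br} proved that an absolutely partially hyperbolic diffeomorphism with quasi-isometric strong foliations is dynamically coherent. Brin, Burago and Ivanov \cite{BBI09} verified this hypothesis on $\T^3$; see Potrie \cite{Po} for pointwise partial hyperbolicity. Humbert obtained the formula $h^u_{\mathrm{top}}(f)=\ln(\lambda_1\cdots\lambda_{d_u})$ for smooth Anosov maps with expanding center, on $\T^3$ in \cite{Hum1}, and on $\T^d$ in \cite{Hum2} when $f$ is joined to $A$ through partially hyperbolic maps. These results show that the dimension four is optimal for the three conclusions of Theorem \ref{theo1}. Conversely, Theorem \ref{theo1} shows that the additional hypotheses of \cite{FPS,GS,Hum2} cannot be dropped.

\subsubsection{Incoherent examples}
Wilkinson \cite{Wi} observed that Smale's Anosov automorphism of a six dimensional nilmanifold has a non-integrable center, see also \cite{BW}. The reason is a non-zero Lie bracket, so this has no analogue for automorphisms of tori. Rodriguez Hertz, Rodriguez Hertz and Ures \cite{RRU} gave an incoherent example on $\T^3$, which is neither Anosov nor absolutely partially hyperbolic. We are not aware of an earlier incoherent element of $\An$, nor of one whose linear part lies outside $\An$.

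\subsubsection{Techniques}
We use the corrugations of Nash and Kuiper \cite{Na,Ku}, which underlie Gromov's convex integration \cite{Gr}, in the explicit form of \cite{CDS}. As in the work of M\"uller and \v Sver\'ak \cite{MS}, the volume is preserved by using flows of divergence free fields. Proposition \ref{proptilt} is related to the classical fact that a contact structure on $\T^3$ can be isotoped arbitrarily close to a linear foliation, see \cite{ET}. Compositions of shears with large powers of an automorphism appear for instance in \cite{BC}. The proof of Theorem \ref{theo2}(2) uses the stable saturation of center curves, as in \cite{BBI04}, and the minimality of the linear stable foliation, as in \cite[\S 2]{GS}.

\subsection{Structure of the paper}
In \S\ref{preli}, we fix the notation, recall a cone criterion and explain how to modulate a family of shears while preserving the volume.

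Theorem \ref{theo1} is proved in \S\ref{sec3}--\S\ref{sec5}. We describe the argument on $\T^4$. In the linear unstable leaves, we choose a non-integrable plane field $\ker\alpha$. We want the complement $\mathcal C$ of a very thin cone around $\ker\alpha$ to be forward invariant. Then $E_c$ is so close to $\ker \alpha$ that Stokes' formula rules out integral surfaces. The map is a composition of three factors:
\begin{itemize}
\item a corrugation, built in \S\ref{sec3}, stretches $\mathcal C$ into a thin cone around a rapidly varying direction contained in $\ker\alpha$;
\item the automorphism $A$ dilates the leaves so much that this direction becomes almost constant at unit scale;
\item a slowly modulated composition of shears, built in \S\ref{sec4}, brings the thin cone back inside $\mathcal C$.
\end{itemize}
The argument closes because the bounds on the third factor do not depend on the first one, so the aperture of $\mathcal C$ can be chosen in advance.

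In \S\ref{sec6}, which does not use the construction, we treat the case $d_c=1$.

\section{Preliminaries}
\label{preli}
Vectors carry the Euclidean norm $|\cdot|$, linear maps the operator norm $\|\cdot\|$, and $\|\cdot\|_\infty$ is the supremum over the base point. For a vector $v$ and a covector $\omega$, we write $v\otimes\omega$ for the map $\xi\mapsto\omega(\xi)v$. Functions on a torus are identified with periodic functions.

\subsection{Foliations and conjugacy}
\label{secfol}
The set $\An$ is $C^1$-open. The bundles depend continuously on $f$, and nearby maps satisfy \eqref{eq:def} with nearby rates. The bundles $E_s,E_{cu},E_u$ are tangent to invariant foliations $\W^s,\W^{cu},\W^u$ with $C^1$ leaves. We use the same symbols for their lifts to $\R^d$. Let $d^u$ be the distance along $\W^u$ and $\W^u(x,r)$ the corresponding ball. The foliation $\W^u$ is \emph{quasi-isometric} if there is $C>0$ such that $d^u(x,y)\leq C|x-y|+C$ whenever $x,y\in\R^d$ lie in the same leaf. The \emph{unstable topological entropy} is, see \cite{SX,HHW},
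\begin{equation}
\label{eq:hu}
h^u_{\mathrm{top}}(f):=\sup_{x}\limsup_{n\to+\infty}\frac1n\ln \mathrm{Vol}\big(f^n\W^u(x,1)\big).
\end{equation}
Let $F$ be a lift of $f$ to $\R^d$. The Franks--Manning theorem \cite[Theorem 18.6.1]{KH} gives a homeomorphism $H$ of $\R^d$ such that
\begin{equation}
\label{eq:conj}
H\circ F=A\circ H,\qquad H-\Id \text{ is $\Z^d$-periodic}.
\end{equation}
It maps the leaves of $\W^s$ and $\W^{cu}$ onto the translates of the stable and unstable spaces of~$A$.

\subsection{A cone criterion}
We need the following version of a standard statement.

\begin{lemm}
\label{lemmcone}
Let $f$ be a homeomorphism of $\T^d$ and $1\leq k<m$. Let $L_p\in\mathrm{GL}_m(\R)$ and $\alpha_p\in \mathrm{Hom}(\R^m,\R^k)$ depend continuously on $p\in\T^d$, with $\alpha_p\alpha_p^T\geq \Id$. Suppose that for some $\delta\in(0,1)$, $\sigma>0$ and all $p,\xi$,
\begin{align}
\label{eq:cone1}
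|\alpha_p\xi|\geq\delta|\xi| \ &\Rightarrow\ |\alpha_{f(p)}L_p\xi|\geq \max\big(2\delta|L_p\xi|,\,2\sigma|\alpha_p\xi|\big),\\
\label{eq:cone2}
|\alpha_p\xi|\leq\delta|\xi| \ &\Rightarrow\ |L_p\xi|\leq\sigma|\xi|.
\end{align}
Let $L^n_p$ be the cocycle generated by $L$. There are $c>0$ and a continuous invariant splitting $\R^m=E(p)\oplus E'(p)$, with $\dim E'=k$, such that for $n\geq 0$,
$$|\alpha_p\xi|\leq\delta|\xi| \text{ and } |L^n_p\xi|\leq\sigma^n|\xi| \text{ on } E(p),\qquad |L_p^n\xi|\geq c(2\sigma)^n|\xi| \text{ on } E'(p).$$
\end{lemm}

\begin{proof}
The cones $\mathcal C_p:=\{|\alpha_p\xi|\geq\delta|\xi|\}$ are forward invariant and contain $(\ker\alpha_p)^\perp$. Choose limit points $E(p)$ of $(L^n_p)^{-1}\ker\alpha_{f^np}$ and $E'(p)$ of $L^n_{f^{-n}p}(\ker\alpha_{f^{-n}p})^\perp$ as $n\to+\infty$. The forward iterates of a vector of $E(p)$ satisfy the hypothesis of \eqref{eq:cone2}, and all iterates of a vector of $E'(p)$ satisfy that of \eqref{eq:cone1}. This gives the stated bounds, as well as $|L_p^{-n}\xi|\leq c^{-1}(2\sigma)^{-n}|\xi|$ on $E'(p)$. Hence the two spaces are complementary, and $E(p)$ is the set of vectors with forward growth $O(\sigma^n)$. So $E$ is invariant and $|L^{-n}_p\xi|\geq\sigma^{-n}|\xi|$ on it. It follows that $E'(p)$ is the set of vectors with backward decay $O((2\sigma)^{-n})$, so $E'$ is invariant too. The bounds are uniform and pass to limits in $p$, which gives the continuity.
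\end{proof}

\subsection{Slowly modulated shears}
Let $\mathcal D$ be the group of smooth volume preserving diffeomorphisms of $\R^m$ which commute with the translations of $\Z^m$ and are isotopic to $\Id$ among such maps.

\begin{defi}
A family $(\phi_b)$ in $\mathcal D$, indexed by a manifold, is \emph{admissible} if $\phi_b$ is the composition of the time-one maps of finitely many vector fields $u(b,\cdot)$ on $\T^m$, each of which is jointly smooth in all variables, divergence free and of zero mean.
\end{defi}

The next lemma lets the parameter $b$ depend slowly on the point.

\begin{lemm}
\label{lemmmod}
Let $(\phi_b)_{b\in\T^m}$ be admissible. There is a map $U^M(b,v)\in\R^m$, smooth in $(M,b,v)\in \mathrm M_m(\R)\times\T^m\times\T^m$, such that $\phi_b(v)=v+U^0(b,v)$ and every
\begin{equation}
\label{eq:Psi}
\Psi_{M,b,v}:\xi\mapsto \xi+U^M(b+M\xi,v+\xi)
\end{equation}
is a volume preserving diffeomorphism of $\R^m$. Moreover, $U$ is smoothly homotopic to $0$ through maps having the latter property. As $M\to0$, uniformly in $(b,v)$,
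\begin{equation}
\label{eq:mod}
v+U^M(b,v)=\phi_b(v)+O(\|M\|),\qquad d\Psi_{M,b,v}(0)=d\phi_b(v)+O(\|M\|).
\end{equation}
\end{lemm}

\begin{proof}
Let $u(b,v)$ be one of the vector fields defining $\phi_b$. Its divergence and its mean vanish, so $u_i=\sum_j\partial_{v_j}\Omega_{ij}$ with $\Omega_{ij}:=\Delta_v^{-1}(\partial_{v_j}u_i-\partial_{v_i}u_j)$. Consider the bounded vector field on $\R^m$ with components
$$X_i(\xi):=\sum_j\partial_{\xi_j}\big[\Omega_{ij}(b+M\xi,v+\xi)\big].$$
It is divergence free since $\Omega$ is antisymmetric, and it equals $u(b,v+\xi)$ if $M=0$. Let $\Psi_{M,b,v}$ be the composition of the time-one maps of these fields, in the same order as for $\phi_b$. Each factor satisfies the identity
$$\Psi_{M,b,v}(\xi+\xi')=\xi+\Psi_{M,b+M\xi,v+\xi}(\xi'),$$
hence so does the composition. Thus \eqref{eq:Psi} holds with $U^M(b,v):=\Psi_{M,b,v}(0)$. Multiplying all the fields by $t\in[0,1]$ gives the homotopy. Finally, \eqref{eq:mod} follows from the smoothness of $U$ and from $d\Psi_{M,b,v}(0)=\Id+\partial_vU^M+(\partial_bU^M)M$.
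\end{proof}

\section{Corrugations along a plane field}
\label{sec3}
In this section and the next one, we fix integers $1\leq k\leq m-2$ and work on $\T^m$ with coordinates $(y_1,y_2,x_1,\dots,x_{m-2})$, in this order. We put $e_j:=\partial_{x_j}$. For $\epsilon>0$ and $1\leq j\leq k$, define
\begin{equation}
\label{eq:alpha}
\beta_j:=\cos(2\pi jy_2)\,dy_1+\cos(2\pi jy_1)\,dy_2,\qquad \alpha_j:=dx_j+\epsilon\beta_j.
\end{equation}
We regard $\alpha$, $\beta$ and $dx:=(dx_1,\dots,dx_k)$ as forms with values in $\R^k$. One has $\alpha\alpha^T\geq\Id$ and
$$\alpha=dx\circ\Theta,\qquad \text{where } \Theta^{\pm1}:=\Id\pm\epsilon\sum_{j=1}^ke_j\otimes\beta_j.$$
Let $Y_j:=\mathrm{Span}(\partial_{y_1},\partial_{y_2},e_1,\dots,e_{j-1})$ be the span of the first $j+1$ coordinate vectors. We denote by $\mathcal F$ the compact set of orthonormal frames $w=(w_1,\dots,w_k)$ with $w_j\in Y_j$ for all $j$. A frame is viewed as an isometric embedding $\R^k\to\R^m$.

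\begin{prop}[Stretching]
\label{propcorr}
For all $\epsilon,R>0$, there are $g\in\mathcal D$ and a smooth map $w:\T^m\to\mathcal F$ such that
\begin{equation}
\label{eq:dg}
\|dg-R\,\Theta^{-1}w\,\alpha\|_\infty\leq2.
\end{equation}
\end{prop}

The map $w$ depends on $R$ and oscillates rapidly, but the set $\mathcal F$ does not depend on $\epsilon$ or $R$. We first treat a single form.

\begin{lemm}
\label{lemmcorr}
Let $\omega$ be a smooth nowhere vanishing $1$-form on $\T^m$, and let $V:\T^m\to \mathrm{Hom}_\R(\mathbb C,\R^m)$ be smooth with $\omega\circ V=0$. For every $\eta>0$, there are $s\in\mathcal D$ and $\vartheta\in C^\infty(\T^m,\R)$ such that
$$\|s-\Id\|_\infty<\eta,\qquad \|ds-\Id-V(e^{i\vartheta})\otimes\omega\|_\infty<\eta.$$
\end{lemm}

\begin{proof}
Let $\rho\in(0,1)$. Choose smooth functions $\chi_1,\dots,\chi_N$ with $\sum\chi_j^2=1$, such that each point lies in at most $2^m$ of their supports. If the supports are small enough, there are rational covectors $\omega_j\neq0$ and $\R$-linear maps $V_j:\mathbb C\to\ker\omega_j$ which are $\rho$-close to $\omega$ and $V$ on $\mathrm{supp}\,\chi_j$.

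\textbf{The amplitudes.} Put $r_j:=\rho+(1-\rho)\sum_{l\leq j}\chi_l^2$, so that $r_0=\rho$ and $r_N=1$. Let $J_0(a)=\int_0^1e^{ia\cos2\pi t}dt$ be the Bessel function and $a_*$ its first positive zero. The function $J_0$ is even, $J_0''(0)<0$ and $J_0'<0$ on $(0,a_*]$. Hence $1-J_0=\psi^2$ for an odd diffeomorphism $\psi:(-a_*,a_*)\to(-1,1)$. The function
$$a_j:=\psi^{-1}\Big(\chi_j\sqrt{(1-\rho)/r_j}\Big)$$
is smooth, vanishes outside $\mathrm{supp}\,\chi_j$ and satisfies $r_jJ_0(a_j)=r_{j-1}$.

\textbf{One corrugation.} We construct inductively smooth functions $z_j=r_je^{i\vartheta_j}$ and maps $S_j\in\mathcal D$, starting from $\vartheta_0=0$ and $S_0=\Id$. By the choice of $a_j$, the function
$$\zeta(b,t):=r_j(b)\,e^{i(\vartheta_{j-1}(b)+a_j(b)\cos2\pi t)}-z_{j-1}(b)$$
has zero mean in $t\in\R/\Z$. Let $\Gamma(b,t)$ be its primitive in $t$ with zero mean, and let $q\geq1$ be an integer such that $q\omega_j$ has integer coefficients. The field $u(b,v):=q^{-1}V_j\Gamma(b,q\omega_j(v))$ has zero mean. Since $\omega_jV_j=0$, it is divergence free and its time-one map is $\phi_b(v)=v+u(b,v)$. Apply Lemma \ref{lemmmod} to this family. For an integer $K\geq1$, set
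$$s_j(p):=p+K^{-1}U^{\Id/K}(p,Kp),\qquad \vartheta_j(p):=\vartheta_{j-1}(p)+a_j(p)\cos\big(2\pi Kq\,\omega_j(p)\big).$$
Then $s_j(p)=K^{-1}\Psi_{\Id/K,0,0}(Kp)$, so $s_j\in\mathcal D$. By \eqref{eq:mod}, as $K\to+\infty$,
$$s_j=\Id+O(K^{-1}),\qquad ds_j=T_j+O(K^{-1}),\qquad T_j:=\Id+V_j(z_j-z_{j-1})\otimes\omega_j.$$
Since $|z_j|\leq1$, one has $\|T_j\|_\infty\leq C$ for some $C\geq1$ depending only on $\omega$ and $V$. Let $S_j:=S_{j-1}\circ s_j$. As $dS_{j-1}$ is uniformly continuous, we can fix $K$ so large that
$$\|S_j-S_{j-1}\|_\infty\leq\rho/N,\qquad \|dS_j-dS_{j-1}T_j\|_\infty\leq\rho\,C^{-N}/N.$$

\textbf{Conclusion.} The map $s:=S_N$ satisfies $\|s-\Id\|_\infty\leq\rho$ and $\|ds-T_1\cdots T_N\|_\infty\leq\rho$. At a given point, $z_j=z_{j-1}$ unless the point lies in $\mathrm{supp}\,\chi_j$, which happens for at most $2^m$ indices. Using also $\omega V=0$, we get
$$T_1\cdots T_N=\prod_{j=1}^N\big(\Id+V(z_j-z_{j-1})\otimes\omega\big)+O(\rho)=\Id+V(z_N-z_0)\otimes\omega+O(\rho),$$
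with constants depending only on $m,\omega,V$. Since $z_0=\rho$ and $z_N=e^{i\vartheta_N}$, it remains to take $\rho$ small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propcorr}]
We prove the following by induction on $0\leq j\leq k$. For every $\eta>0$, there are $g_j\in\mathcal D$ and a smooth field $(w_1,\dots,w_j,n_1,n_2)$ of orthonormal bases of $Y_{j+1}$, with $w_l\in Y_l$, such that
$$\|dg_j-\Theta^{-1}M_j\Theta\|_\infty<\eta,\qquad M_j:=\Id+R\sum_{l\leq j}w_l\otimes dx_l.$$
The case $j=k$, $\eta=1$ gives \eqref{eq:dg}. For $j=0$, take $g_0=\Id$ and $(n_1,n_2)=(\partial_{y_1},\partial_{y_2})$.

Take the data at step $j-1$, with an error $\eta'$. The matrix $M_{j-1}$ is upper triangular with unit diagonal. So it preserves $Y_j$, and $M_{j-1}^{\pm1}$ is bounded in terms of $R$ and $k$ only. Since $dx_j$ vanishes on $Y_j$, the map
$$V(z):=R\,\Theta^{-1}M_{j-1}^{-1}\big(\mathrm{Re}(z)\,n_1+\mathrm{Im}(z)\,n_2\big)$$
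satisfies $\alpha_jV=0$. Apply Lemma \ref{lemmcorr} to $(\alpha_j,V)$, with an error $\eta''$. Put $w_j:=\cos\vartheta\,n_1+\sin\vartheta\,n_2$, and replace $(n_1,n_2)$ by $(-\sin\vartheta\,n_1+\cos\vartheta\,n_2,\,e_j)$. Then $ds$ is $\eta''$-close to
$$\Id+V(e^{i\vartheta})\otimes\alpha_j=\Theta^{-1}M_{j-1}^{-1}M_j\Theta,$$
which is bounded independently of $\eta'$ and $\eta''$. Thus $g_j:=g_{j-1}\circ s$ has the required property if we first take $\eta'$ small, and then $\eta''$ small in terms of the modulus of continuity of $dg_{j-1}$.
\end{proof}

\section{Tilting the plane field}
\label{sec4}
Let $\mathcal L$ be the vector space of constant $\R^k$-valued forms $\ell=(\ell_1,\dots,\ell_k)$ with $\ell_j\in\mathrm{Span}(dy_1,dy_2)$. In this section, we show that $\alpha$ can be moved close to $dx+\ell$ for any $\ell\in\mathcal L$. This would be impossible for a closed form, whose cohomology class is fixed.

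\begin{prop}[Tilting]
\label{proptilt}
There is $C_0>0$, depending only on $k$, such that for every $\epsilon>0$ there is an admissible family $(\Phi_\ell)_{\ell\in\mathcal L}$ with
\begin{equation}
\label{eq:tilt}
\forall\ell\in\mathcal L,\quad \|\Phi_\ell^*\alpha-(dx+\ell)\|_\infty\leq C_0\epsilon.
\end{equation}
\end{prop}

\begin{proof}
Write $c_j(t):=\cos(2\pi jt)$ and $\epsilon^{-1}\ell_j=s_j\,dy_1+t_j\,dy_2$. For smooth functions $\varphi,\psi$ on $\R/\Z$ with zero mean, consider the area preserving maps of $\T^2$
$$h_1(y):=(y_1+\varphi(y_2),y_2),\qquad h_2(y):=(y_1,y_2+\psi(y_1)),\qquad h:=h_1\circ h_2.$$

\textbf{The mean of $h^*\beta_j$ can be prescribed.} One has
$$h_1^*\beta_j=c_j(y_2)\,dy_1+\big[c_j(y_2)\varphi'(y_2)+c_j(y_1+\varphi(y_2))\big]dy_2.$$
Pull back by $h_2$ and integrate over $\T^2$. Since $\int c_j=\int\psi'=0$, the mean of $h^*\beta_j$ is
\begin{equation}
\label{eq:mean}
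\Big(\int_0^1\tilde c_j\psi'\Big)dy_1+\Big(\int_0^1c_j\varphi'\Big)dy_2,\qquad \tilde c_j(t):=\int_0^1c_j(t+\varphi(r))\,dr.
\end{equation}
The functions $1,c_1',\dots,c_k'$ are linearly independent on $(0,1/4)$. So there are smooth functions $\varphi_1,\dots,\varphi_k$, supported in this interval, with $\int\varphi_l=0$ and $\int c_j\varphi_l'=\delta_{jl}$. Take $\varphi:=\sum_lt_l\varphi_l$. Then
$$\tilde c_j(t)=\mathrm{Re}\big(\gamma_je^{2\pi ijt}\big),\qquad \gamma_j:=\int_0^1e^{2\pi ij\varphi(r)}dr,\qquad \mathrm{Re}\,\gamma_j\geq\tfrac34-\tfrac14>0.$$
The $\tilde c_j$ have zero mean, are orthogonal in $L^2$, and $\int\tilde c_j^{\,2}=|\gamma_j|^2/2$. Let $\psi$ be the primitive of $\sum_l2s_l|\gamma_l|^{-2}\tilde c_l$ with zero mean. Then $\varphi$ and $\psi$ depend smoothly on $\ell$, and \eqref{eq:mean} equals $\epsilon^{-1}\ell_j$ for all $j$.

\textbf{The exact part can be removed.} The Hodge decomposition on $\T^2$ gives
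$$h^*\beta_j=\epsilon^{-1}\ell_j+dG_j+\hat\beta_j,$$
where $G_j$ has zero mean and depends smoothly on $\ell$, and $\hat\beta_j$ is coexact with $d\hat\beta_j=h^*d\beta_j$. The gradient of the Green function of $\T^2$ is integrable and $h$ preserves the area. Hence, for an absolute constant $C$,
$$\|\hat\beta_j\|_\infty\leq C\|h^*d\beta_j\|_\infty=C\|d\beta_j\|_\infty.$$
Define $\Phi_\ell(y,x):=\big(h(y),\,x-\epsilon\sum_{j\leq k}G_j(y)e_j\big)$. It is the composition of the time-one maps of $\varphi(y_2)\partial_{y_1}$, $\psi(y_1)\partial_{y_2}$ and $-\epsilon\sum_jG_j(y)e_j$, so the family is admissible. Finally, $\Phi_\ell^*\alpha_j=dx_j+\ell_j+\epsilon\hat\beta_j$, which gives \eqref{eq:tilt}.
\end{proof}

We now choose $\ell$ as a function of the frame. We say that a matrix $B_0\in\mathrm M_m(\R)$, not necessarily invertible, is in \emph{general position} if its leading principal minors of orders $2,\dots,k+1$ are non-zero.

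\begin{lemm}
\label{lemmsel}
Every matrix of rank at least $k+1$ is conjugate to one in general position. If $B_0$ is in general position, there is a map $\ell:\mathcal F\to\mathcal L$, given by rational functions without poles on $\mathcal F$, such that
$$\forall w\in\mathcal F,\quad \det\big((dx+\ell(w))B_0w\big)=1.$$
\end{lemm}

\begin{proof}
Let $B_0$ have rank at least $k+1$ and let $j\leq k+1$. Choose a $j$-dimensional space $Y$ on which $B_0$ is injective, and a common complement $Y'$ of $Y$ and $B_0Y$. In a basis adapted to $Y\oplus Y'$, the leading minor of order $j$ is non-zero. Each of these minors is therefore a non-zero rational function of the basis, and a generic basis works for all of them.

Suppose now that $B_0$ is in general position. We construct inductively $\ell_j$ and vectors $u_j\in w_j+\mathrm{Span}(w_1,\dots,w_{j-1})$ such that
\begin{equation}
\label{eq:tri}
(dx_l+\ell_l)(B_0u_j)=0\ \text{ for } l<j,\qquad (dx_j+\ell_j)(B_0u_j)=1.
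\end{equation}
If we write $u_j=w_j+\sum_{l<j}a_lu_l$, the first conditions form a triangular system with unit diagonal, which determines the $a_l$. Note that $u_j\in Y_j\setminus\{0\}$. Let $\xi\in\R^2$ be the $y$-component of $B_0u_j$. If $\xi=0$, then $dx_l(B_0u_j)=0$ for $l<j$ as well, so the first $j+1$ coordinates of $B_0u_j$ vanish. This contradicts the general position. Hence we can set
$$\ell_j:=\frac{1-dx_j(B_0u_j)}{|\xi|^2}\,(\xi_1dy_1+\xi_2dy_2).$$
By \eqref{eq:tri}, the matrix $\big((dx_l+\ell_l)(B_0u_j)\big)_{l,j}$ has determinant one. So does the change of basis from $(w_j)$ to $(u_j)$, and the lemma follows.
\end{proof}

\section{Construction of the Anosov diffeomorphisms}
\label{sec5}
\subsection{An invariant cone field}
Let $A$ be an integer $d\times d$ matrix with $\det A\neq0$, and let $Z\subset\R^d$ be an invariant subspace of dimension $m$. Let $\Pi:\R^d\to\R^m$ be a linear map with integer coefficients whose restriction to $Z$ is invertible. We put
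$$\iota:=(\Pi|_Z)^{-1},\qquad B:=\Pi A\iota,\qquad \alpha_p:=\alpha(\Pi p)\ \text{ for } p\in\T^d.$$
Thus $A\iota=\iota B$. We call \emph{$Z$-deformation of $A$} a smooth diffeomorphism $F$ of $\R^d$ such that $F-A$ is $\Z^d$-periodic with values in $Z$ and $\det dF=\det A$, and which is isotopic to $A$ among such maps. It induces a map $f$ of $\T^d$.

\begin{prop}
\label{propmain}
Let $1\leq k\leq m-2$ and let $B_0\in\mathrm M_m(\R)$ be in general position. There are $\epsilon,\delta,\eta\in(0,1)$ and $C_*>0$, depending only on $k$ and $B_0$, such that
\begin{equation}
\label{eq:small}
\epsilon\|\beta\|_\infty\leq1/4,\qquad \delta\leq\epsilon/8,
\end{equation}
and the following holds. Let $(A,Z,\Pi)$ be as above, and suppose that for some $\mu>0$,
\begin{equation}
\label{eq:B}
\|\mu^{-1}B-B_0\|\leq\eta,\qquad \|B^{-1}\|\leq\eta.
\end{equation}
Then there are a $Z$-deformation $F$ of $A$ and a number $\sigma$, with $2\|B\|\leq\sigma\leq C_*\mu/2$, such that $L_p:=\Pi\,dF_p\,\iota$ satisfies \eqref{eq:cone1}, \eqref{eq:cone2} and
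\begin{equation}
\label{eq:exp}
\forall p,\xi,\quad 2|\xi|\leq|L_p\xi|\leq C_*\mu|\xi|.
\end{equation}
\end{prop}

\begin{proof}
\textbf{Choice of the constants.} Let $\ell:\mathcal F\to\mathcal L$ be given by Lemma \ref{lemmsel}. By compactness, there are $c>0$ and $\eta_0\in(0,1/4]$ such that for all $w\in\mathcal F$,
\begin{equation}
\label{eq:trans}
\forall t\in\R^k,\quad |\omega B'\Theta'w\,t|\geq c|t|,
\end{equation}
whenever $\omega$, $B'$ and $\Theta'$ are $\eta_0$-close to $dx+\ell(w)$, $B_0$ and $\Id$ respectively. Fix $\epsilon\in(0,1)$ with $\epsilon\|\beta\|_\infty\leq\eta_0$ and $C_0\epsilon\leq\eta_0/2$. Then $\|\Theta^{-1}-\Id\|_\infty\leq\eta_0$ and $\|\alpha\|_\infty\leq2$. Let $(\Phi_\ell)$ be given by Proposition \ref{proptilt}. Let $C_1\geq1$ bound $\|(d\Phi_\ell)^{\pm1}\|_\infty$ for $\ell$ in the compact set $\ell(\mathcal F)$. Put
$$C_2:=4C_1(\|B_0\|+1),\qquad \delta:=\tfrac18\min(\epsilon,\,c/C_2).$$
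Only now do we apply Proposition \ref{propcorr}, with $R=\delta^{-2}$, to get $g$ and $w$. We then apply Lemma \ref{lemmmod} to the admissible family
$$\phi_b:=\Phi_{\ell(w(g^{-1}b))},\qquad b\in\T^m.$$
None of these objects depends on $(A,Z,\Pi)$. The constant $\eta\leq\eta_0$ will be chosen last.

\textbf{Definition of $F$.} Let $F:=F_1\circ\hat g$, where
$$\hat g(p):=p+\iota\big(g(\Pi p)-\Pi p\big),\qquad F_1(p):=Ap+\iota\,U^{B^{-1}}(\Pi p,\Pi Ap).$$
In the decomposition $\R^d=Z\oplus\ker\Pi$, the map $\hat g$ is $g\times\Id$. For $F_1$, \eqref{eq:Psi} gives
\begin{equation}
\label{eq:leaf}
F_1(p+\iota B^{-1}\xi)=Ap+\iota\,\Psi_{B^{-1},\Pi p,\Pi Ap}(\xi).
\end{equation}
So $F_1$ maps $p+Z$ diffeomorphically onto $Ap+Z$, with Jacobian $\det B$, and acts as $A$ on $\R^d/Z$. Hence $F$ is a diffeomorphism with Jacobian $\det A$. The map $F-A$ takes values in $Z$, and it is periodic because $A$ and $\Pi$ have integer coefficients. Deforming $g$ to $\Id$ and $U$ to $0$ shows that $F$ is a $Z$-deformation of $A$.

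\textbf{The differential along $Z$.} Fix $p$, and evaluate $w$, $\Theta$ and $dg$ at $\Pi p$. Put $b:=\Pi\hat g(p)=g(\Pi p)$, $v:=\Pi A\hat g(p)$ and $\Phi:=\phi_b=\Phi_{\ell(w)}$. By \eqref{eq:leaf} and \eqref{eq:mod},
$$L_p=JB\,dg,\qquad J:=d\Psi_{B^{-1},b,v}(0)=d\Phi(v)+O(\eta),\qquad \Pi F(p)=\Phi(v)+O(\eta),$$
with constants depending only on the objects fixed in the first step. It follows that $\alpha_{f(p)}J=(\Phi^*\alpha)(v)+O(\eta)$. By \eqref{eq:tilt}, if $\eta$ is small enough,
\begin{equation}
\label{eq:J}
\|J^{\pm1}\|\leq2C_1,\qquad \|\alpha_{f(p)}J-(dx+\ell(w))\|\leq\eta_0.
\end{equation}
We also require $2C_1\eta\|(dg)^{-1}\|_\infty\leq1/2$, which gives the lower bound in \eqref{eq:exp}. Let $N_p:=J\mu^{-1}B\,\Theta^{-1}w$. From \eqref{eq:dg}, \eqref{eq:trans} and \eqref{eq:J}, we get
\begin{equation}
\label{eq:rank}
\|\mu^{-1}L_p-\delta^{-2}N_p\alpha_p\|\leq C_2,\qquad \|N_p\|\leq C_2,\qquad |\alpha_{f(p)}N_pt|\geq c|t|\ \text{ for } t\in\R^k.
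\end{equation}

\textbf{The cone conditions.} Set $\sigma:=2C_2\mu/\delta$ and $C_*:=3C_2/\delta^2$. Then $2\|B\|\leq\sigma\leq C_*\mu/2$, and \eqref{eq:rank} gives the upper bound in \eqref{eq:exp}. If $|\alpha_p\xi|\leq\delta|\xi|$, then
$$|L_p\xi|\leq\mu C_2(\delta^{-1}+1)|\xi|\leq\sigma|\xi|,$$
which is \eqref{eq:cone2}. Suppose that $|\alpha_p\xi|\geq\delta|\xi|$. Since $c\geq8C_2\delta$, \eqref{eq:rank} gives
\begin{align*}
|\alpha_{f(p)}L_p\xi|&\geq\mu\big(c\delta^{-2}-2C_2\delta^{-1}\big)|\alpha_p\xi|\geq2\sigma|\alpha_p\xi|,\\
\delta|L_p\xi|&\leq\mu C_2\big(\delta^{-1}+1\big)|\alpha_p\xi|\leq\sigma|\alpha_p\xi|.
\end{align*}
These two inequalities imply \eqref{eq:cone1}.
\end{proof}

\begin{rem}
Take $d=m\geq3$, $Z=\R^d$, $\Pi=B_0=\Id$ and $A=N\,\Id$ with $N$ large. Proposition \ref{propmain} then gives an expanding map of $\T^d$ which is homotopic to $x\mapsto Nx$ and has a strictly invariant cone field.
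\end{rem}

\subsection{Proof of Theorem \ref{theo1}}
Suppose that no $\Lambda$ works. Then the conclusion fails for a sequence of matrices $A_j$ with $\lambda_{d_u}\leq\kappa\lambda_{d_u+1}$ and $\lambda_{d_u+d_c}\to+\infty$. We will reach a contradiction by proving the conclusion for some $A_j$.

\textbf{Reduction to Proposition \ref{propmain}.} Let $\mu_j:=\lambda_{d_u}(A_j)$. After extraction, each ratio $\lambda_l(A_j)/\mu_j$ converges in $[0,+\infty]$. Let $q<d_u$ be the number of infinite limits, and put $k:=d_u-q$ and $m:=k+d_c$. Since $d_c\geq2$, one has $1\leq k\leq m-2$. For large $j$, there is an $A_j$-invariant splitting
$$\R^d=S_j\oplus Z_j\oplus Q_j,$$
where $S_j$ is the stable space, $Q_j$ corresponds to the $q$ eigenvalues of largest modulus (so $Q_j=0$ if $q=0$), and $\dim Z_j=m$.

By the real Jordan form, there is an isomorphism $Z_j\to\R^m$ which conjugates $A_j|_{Z_j}$ to a matrix $B_j$ at distance at most $1$ from a normal matrix with singular values $\lambda_{q+1},\dots,\lambda_{d_u+d_c}$. Hence $\|B_j^{-1}\|\to0$. After another extraction, $\mu_j^{-1}B_j$ converges to a matrix $B_0$ which has at least $k+1$ singular values bounded below by $1/\kappa$. By Lemma \ref{lemmsel}, after conjugating all the $B_j$ by one fixed matrix, we may assume that $B_0$ is in general position.

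Extend the isomorphism $Z_j\to\R^m$ linearly to $\R^d$, approximate it by a rational map and clear the denominators. This gives an integer matrix $\Pi_j$ and changes $B_j$ as little as we wish. Thus, for large $j$, condition \eqref{eq:B} holds and all eigenvalues of $A_j|_{Q_j}$ have modulus larger than $C_*\mu_j$. We fix such a $j$ and drop it from the notation. Proposition \ref{propmain} gives a smooth volume preserving diffeomorphism $f$ of $\T^d$, isotopic to $A$.

\textbf{The map $f$ belongs to $\An$.} The map $T_p:=df_p-A$ takes values in $Z$, so $df$ preserves $Z$. By Lemma \ref{lemmcone}, there is an invariant splitting $Z=\iota E\oplus\iota E'$ with $\dim E=d_c$. By \eqref{eq:exp}, the series
$$\Gamma_S(p):=-\sum_{n\geq0}\big(df_p^{n+1}|_Z\big)^{-1}T_{f^np}A^n|_S,\qquad \Gamma_Q(p):=\sum_{n\geq0}df^n_{f^{-n}p}\,T_{f^{-n-1}p}A^{-n-1}|_Q$$
converge uniformly. Both take values in $Z$ and solve $\Gamma(f(p))A=T_p+df_p\Gamma(p)$. Their graphs $E_s\subset S\oplus Z$ and $E_Q\subset Q\oplus Z$ are therefore continuous invariant bundles, on which $df$ is conjugate to $A|_S$ and $A|_Q$ respectively. Put
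$$E_c:=\iota E,\qquad E_u:=\iota E'\oplus E_Q.$$
Since $2\sigma\leq C_*\mu$, the inequalities \eqref{eq:def} hold with $\nu_c=\sigma$ and $\nu_u=2\sigma$. Moreover, $\sigma\geq2\|B\|\geq2\lambda_{q+1}$. So for some $c'>0$,
$$|\det(df^n|_{E_u})|\geq c'\big(\lambda_1\cdots\lambda_q(2\sigma)^k\big)^n\geq c'(4\lambda_1\cdots\lambda_{d_u})^n.$$
Recall also that $E_c\subset Z$ and that $|\alpha_p\Pi\xi|\leq\delta|\Pi\xi|$ on $E_c(p)$. By continuity, $f$ has a $C^1$-neighborhood $\mathcal U\subset\An$ in which every map has linear part $A$ and satisfies, for some $C>0$,
\begin{gather}
\label{eq:U1}
\forall\xi\in E_c(p),\quad |\xi|\leq C|\Pi\xi|,\qquad |\alpha_p\Pi\xi|\leq2\delta|\Pi\xi|,\\
\label{eq:U2}
\forall n\geq0,\quad \|df^{-n}|_{E_u}\|\leq C\sigma^{-n},\qquad |\det(df^n|_{E_u})|\geq C^{-1}(2\lambda_1\cdots\lambda_{d_u})^n.
\end{gather}
From now on, $f$ is any element of $\mathcal U$ and $F$ is a lift of $f$.

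\textbf{There is no integral manifold.} Let $\pi:\R^m\to\R^{d_c}$ be the projection which forgets $x_1,\dots,x_k$. Let $\xi\in E_c(p)$. By \eqref{eq:small} and \eqref{eq:U1}, one has $|dx(\Pi\xi)|\leq(2\delta+\frac14)|\Pi\xi|\leq\frac12|\Pi\xi|$. Hence $|\Pi\xi|\leq2|\pi\Pi\xi|$, and
\begin{equation}
\label{eq:proj}
|\xi|\leq2C|\pi\Pi\xi|,\qquad |\alpha_p\Pi\xi|\leq4\delta|\pi\Pi\xi|.
\end{equation}
Suppose that $D\subset\R^d$ is a $C^1$ submanifold of dimension $d_c$ tangent to $E_c$, and let $p\in D$. Since $E_c$ is uniformly expanded, there are $r_n\to+\infty$ such that the closed ball of radius $r_n$ around $F^n(p)$ in $F^n(D)$, for the intrinsic metric, is compact. By \eqref{eq:proj}, the map $\pi\Pi:F^n(D)\to\R^{d_c}$ is a local diffeomorphism, and the inverse of its differential is bounded by $2C$. Lifting radial segments, we obtain a $C^1$ right inverse of this map on a Euclidean ball of radius $r_n/(2C)$.

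For large $n$, this ball contains a rectangle $\Sigma$ parallel to the $y$-plane, whose projection to that plane is an integer translate of $[0,1]\times[0,\frac12]$. Lift $\partial\Sigma$ to $F^n(D)$ and apply $\Pi$. We get a closed curve $\gamma$ in $\R^m$ with $\pi\gamma=\partial\Sigma$. Since $\partial\Sigma$ has length $3$, \eqref{eq:alpha} and \eqref{eq:proj} give
$$2\epsilon=\epsilon\int_{\partial\Sigma}\beta_1=\int_\gamma(dx_1+\epsilon\beta_1)\leq12\delta\leq\tfrac32\epsilon,$$
a contradiction. Next, a $C^1$ submanifold of dimension $d_s+d_c$ tangent to $E_{cs}$ would meet a leaf of $\W^{cu}$ transversally, along an integral manifold of $E_c$. This proves (1).

\textbf{Growth of the strong unstable leaves.} Let $H$ be as in \eqref{eq:conj}, and let $H_Q$ be its component in $Q$. The leaves of $\W^u$ have dimension $d_u>\dim Q$. By invariance of domain, $H_Q$ is not injective on a leaf. So there are $x\neq y$ in the same leaf with $H(x)-H(y)\in S\oplus Z$. The spectral radius of $A$ on $S\oplus Z$ is $\lambda_{q+1}\leq\sigma/2$, so
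$$|F^nx-F^ny|\leq2\|H-\Id\|_\infty+|A^n(H(x)-H(y))|=o(\sigma^n).$$
On the other hand, $d^u(F^nx,F^ny)\geq C^{-1}\sigma^nd^u(x,y)$ by \eqref{eq:U2}. This proves (2). Finally, (3) follows from \eqref{eq:hu} and the second bound in \eqref{eq:U2}. \qed

\subsection{Consequences}
\begin{proof}[Proof of Corollary \ref{cor1}]
Let $r:=d_c+d_u$, and let $A\in\mathrm{SL}_d(\Z)$ be the companion matrix of
$$P_N(t):=t^{d_s}\prod_{l=1}^r(t-lN)+(-1)^d.$$
As the integer $N$ tends to infinity, $N^{-r}P_N(t)\to(-1)^rr!\,t^{d_s}$ and $N^{-d}P_N(Nt)\to t^{d_s}\prod_l(t-l)$, locally uniformly on $\mathbb C$. So $d_s$ roots of $P_N$ tend to $0$, and the others are asymptotic to $N,2N,\dots,rN$. In particular, $\lambda_{d_u}/\lambda_{d_u+1}\to(d_c+1)/d_c\in(1,2)$. For large $N$, the matrix $A$ belongs to $\An$ and Theorem \ref{theo1} applies with $\kappa=2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo2}(1)]
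If $\lambda_{d_u}>\lambda_{d_u+1}$, then $A^n$ itself belongs to $\An$. Otherwise, $A^n$ satisfies \eqref{eq:hyp} with $\kappa=1$ for all large $n$.
\end{proof}

\section{The case of a one dimensional center}
\label{sec6}
In this section, we prove the following proposition, which implies Theorem \ref{theo2}(2).

\begin{prop}
\label{propone}
Let $f\in\mathcal A_{d_s,1,d_u}$ satisfy \eqref{eq:def}. Then its linear part $A$ satisfies $\lambda_{d_u+1}\leq\nu_c<\nu_u\leq\lambda_{d_u}$.
\end{prop}

We work on $\R^d$, with $F$ and $H$ as in \eqref{eq:conj}. Let $S$ and $U$ be the stable and unstable spaces of $A$. The maps $\tau_v(x):=H^{-1}(H(x)+v)$ define an action of $\R^d$. One has $F\tau_v=\tau_{Av}F$, and $\tau_v\to\Id$ uniformly as $v\to0$. For $v\in\Z^d$, the map $\tau_v$ is the translation by $v$.

Choose a continuous unit vector field $X$ on $\R^d$ spanning $E_c$. It is $2\Z^d$-periodic. A \emph{center path} is an integral curve of $X$ composed with a continuous non-decreasing change of parameter, defined on a compact interval. Center paths can be concatenated. By uniform continuity, there is $r_0>0$ such that along any center path in the ball $B(x,r_0)$, the function $\langle X(x),\cdot\rangle$ increases by at least half the length travelled. This has two consequences. The reverse of a non-constant center path is not a center path, and, by the Arzel\`a--Ascoli theorem, a uniform limit of center paths is a center path.

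\begin{lemm}
\label{lemmtau}
For every $v\in\R^d$, the map $\tau_v$ sends center paths to center paths.
\end{lemm}

\begin{proof}
This is clear for $v\in2\Z^d$. Since $S+2\Z^d$ is dense, it suffices to consider $v\in S$ and a short, hence injective, integral curve $\gamma$ of $X$. Note that $\gamma$ lies in a leaf of $\W^{cu}$, since it is contracted by $F^{-1}$. So does $\tau_v\gamma$.

Let $x_j\neq y_j$ be points of $\gamma$ with $|x_j-y_j|\to0$, and put $\Delta_j(n):=F^n\tau_vy_j-F^n\tau_vx_j$. We claim that the angle between $\Delta_j(0)$ and $E_c(\tau_vx_j)$ tends to $0$. The angle with $E_{cu}$ does. If the claim fails, then along a subsequence the angle with $E_{cs}$ is at least some $\theta>0$. We may assume that $E_u$ and $E_{cs}$ make an angle larger than $3\theta$ everywhere.

By domination and uniform continuity, there are $N\geq1$ and $r>0$ with the following property. If $0<|y-x|\leq2r$ and $y-x$ makes an angle at least $\theta$ with $E_{cs}(x)$, then $F^Ny-F^Nx$ makes an angle at most $\theta$ with $E_u(F^Nx)$. We take $r$ so small that the chord of a center arc of length at most $r$ makes an angle at most $\theta/2$ with $E_c$ at the endpoints.

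Let $n_j$ be the largest multiple of $N$ such that the arc of $F^n\gamma$ from $F^nx_j$ to $F^ny_j$ has length at most $r$ for all multiples $0\leq n\leq n_j$ of $N$. Then $n_j\to+\infty$, and $|F^{n_j}y_j-F^{n_j}x_j|$ is bounded away from $0$. One has
\begin{equation}
\label{eq:chord}
|\Delta_j(n)-(F^ny_j-F^nx_j)|\leq2\|\tau_{A^nv}-\Id\|_\infty\xrightarrow[n\to+\infty]{}0,
\end{equation}
and $\Delta_j(n)\to0$ as $j\to+\infty$ for each fixed $n$. So for large $j$, one has $|\Delta_j(n)|\leq2r$ for all multiples $0\leq n\leq n_j$ of $N$. By induction, $\Delta_j(n_j)$ makes an angle at most $\theta$ with $E_u$. By \eqref{eq:chord}, it also makes an angle at most $\theta$ with $E_c$ for large $j$. This contradiction proves the claim.

By the claim, the arc $\tau_v\gamma$ is locally the graph of a $C^1$ function and is tangent to $E_c$. So either $\tau_v\gamma$ or its reverse is a center path. The two alternatives partition $S$ into two closed sets, and the first one contains $0$. We conclude by connectedness.
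\end{proof}

\begin{lemm}
\label{lemmline}
There is an eigenvector $v\in U$ of $A$ such that $[0,1]\ni t\mapsto\tau_{tv}x$ is a center path for every $x\in\R^d$.
\end{lemm}

\begin{proof}
Let $\mathcal K$ be the set of $v\in U$ for which all these paths are center paths. It is a closed cone, and $\mathcal K\cap(-\mathcal K)=\{0\}$. It is convex, because a segment with direction $v+v'$ is a uniform limit of staircases with steps $v/j$ and $v'/j$. Since $dF$ either preserves or reverses the orientation of $E_c$, one has $A\mathcal K=\pm\mathcal K$.

Let us check that $\mathcal K\neq\{0\}$. Take an integral curve $\gamma$ of $X$ and, for large $j$, put $v_j:=H\gamma(1/j)-H\gamma(0)\in U\setminus\{0\}$. After extraction, $v_j/|v_j|$ converges to a unit vector $v$. Starting from $H(x)$, concatenate $\lfloor1/|v_j|\rfloor$ translates of $H\gamma|_{[0,1/j]}$, giving them equal times in $[0,1]$. By Lemma \ref{lemmtau}, the image of this path by $H^{-1}$ is a center path. The diameter of $H\gamma([0,1/j])$ tends to $0$, so these center paths converge uniformly to $t\mapsto\tau_{tv}x$. Thus $v\in\mathcal K$.

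Brouwer's theorem, applied to the action of $\pm A$ on the set of rays of $\mathcal K$, now gives an eigenvector in $\mathcal K$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propone}]
Let $v$ be given by Lemma \ref{lemmline}, and let $\lambda$ be the modulus of its eigenvalue. The points $x$ and $\tau_vx$ are joined by a center path. So \eqref{eq:def} and \eqref{eq:conj} give
$$\lambda^n|v|=|HF^n\tau_vx-HF^nx|=O(\nu_c^n),$$
that is, $\lambda\leq\nu_c$. Let $P$ be the projection onto $\R^d/(S\oplus\R v)$, and let $\bar A$ be the map induced by $A$ on this $d_u$-dimensional space. It remains to show that the eigenvalues of $\bar A$ have modulus at least $\nu_u$.

Let $u\in U$ be small. The curve $\R\ni t\mapsto\tau_{u+tv}x$ is proper, so it is a reparametrization of a complete integral curve of $X$. It lies in $\W^{cu}(x)$ and passes through $\tau_ux$, which is close to $x$ in this leaf. The disk $\W^u(x,1)$ is a hypersurface of $\W^{cu}(x)$, uniformly transverse to $X$. Hence the curve meets this disk if $|u|$ is smaller than a constant independent of $x$. At the intersection point, $PH$ takes the value $PH(x)+Pu$. Since $P|_U$ is onto, there is $\rho>0$ such that $PH(\W^u(x,1))\supset B(PH(x),\rho)$ for all $x$. By induction,
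$$\forall x\in\R^d,\ \forall j\geq1,\quad PH\big(\W^u(x,j)\big)\supset B\big(PH(x),j\rho\big).$$
By \eqref{eq:def}, one has $F^n\W^u(x,C)\supset\W^u(F^nx,\nu_u^n)$. Therefore the image by $\bar A^n$ of the bounded set $PH(\W^u(x,C))$ contains a ball of radius $\rho\lfloor\nu_u^n\rfloor$. This means that $\|\bar A^{-n}\|=O(\nu_u^{-n})$, as required.
\end{proof}

\begin{thebibliography}{BBI04}

\bibitem[BC]{BC} P. Berger and P. D. Carrasco, \emph{Non-uniformly hyperbolic diffeomorphisms derived from the standard map}, Comm. Math. Phys. \textbf{329} (2014), 239--262.

\bibitem[Br]{Br} M. Brin, \emph{On dynamical coherence}, Ergodic Theory Dynam. Systems \textbf{23} (2003), 395--401.

\bibitem[BBI04]{BBI04} M. Brin, D. Burago and S. Ivanov, \emph{On partially hyperbolic diffeomorphisms of 3-manifolds with commutative fundamental group}, in Modern Dynamical Systems and Applications, Cambridge Univ. Press, 2004, 307--312.

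\bibitem[BBI09]{BBI09} M. Brin, D. Burago and S. Ivanov, \emph{Dynamical coherence of partially hyperbolic diffeomorphisms of the 3-torus}, J. Mod. Dyn. \textbf{3} (2009), 1--11.

\bibitem[BW]{BW} K. Burns and A. Wilkinson, \emph{Dynamical coherence and center bunching}, Discrete Contin. Dyn. Syst. \textbf{22} (2008), 89--100.

\bibitem[CDS]{CDS} S. Conti, C. De Lellis and L. Sz\'ekelyhidi Jr., \emph{$h$-principle and rigidity for $C^{1,\alpha}$ isometric embeddings}, in Nonlinear Partial Differential Equations, Abel Symp. 7, Springer, 2012, 83--116.

\bibitem[ET]{ET} Y. Eliashberg and W. Thurston, \emph{Confoliations}, University Lecture Series 13, Amer. Math. Soc., 1998.

\bibitem[FPS]{FPS} T. Fisher, R. Potrie and M. Sambarino, \emph{Dynamical coherence of partially hyperbolic diffeomorphisms of tori isotopic to Anosov}, Math. Z. \textbf{278} (2014), 149--168; arXiv:1305.1915.

\bibitem[GS]{GS} A. Gogolev and Y. Shi, \emph{Joint integrability and spectral rigidity for Anosov diffeomorphisms}, Proc. Lond. Math. Soc. \textbf{127} (2023), 1693--1748; arXiv:2207.00704.

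\bibitem[Gr]{Gr} M. Gromov, \emph{Partial Differential Relations}, Springer, 1986.

\bibitem[HHW]{HHW} H. Hu, Y. Hua and W. Wu, \emph{Unstable entropies and variational principle for partially hyperbolic diffeomorphisms}, Adv. Math. \textbf{321} (2017), 31--68.

\bibitem[Hum25]{Hum1} T. Humbert, \emph{Unstable entropy for Anosov diffeomorphisms on the $3$-torus}, arXiv preprint, 2025.

\bibitem[Hum26]{Hum2} T. Humbert, \emph{Unstable entropy for Anosov diffeomorphisms on tori isotopic to Anosov linear maps}, arXiv:2610.24647, 2026.

\bibitem[KH]{KH} A. Katok and B. Hasselblatt, \emph{Introduction to the Modern Theory of Dynamical Systems}, Cambridge Univ. Press, 1995.

\bibitem[Ku]{Ku} N. H. Kuiper, \emph{On $C^1$-isometric imbeddings I, II}, Indag. Math. \textbf{17} (1955), 545--556, 683--689.

\bibitem[MS]{MS} S. M\"uller and V. \v Sver\'ak, \emph{Convex integration with constraints and applications to phase transitions and partial differential equations}, J. Eur. Math. Soc. \textbf{1} (1999), 393--422.

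\bibitem[Na]{Na} J. Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. \textbf{60} (1954), 383--396.

\bibitem[Po]{Po} R. Potrie, \emph{Partial hyperbolicity and foliations in $\T^3$}, J. Mod. Dyn. \textbf{9} (2015), 81--121.

\bibitem[RRU]{RRU} F. Rodriguez Hertz, M. A. Rodriguez Hertz and R. Ures, \emph{A non-dynamically coherent example on $\T^3$}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{33} (2016), 1023--1032.

\bibitem[SX]{SX} R. Saghin and Z. Xia, \emph{Geometric expansion, Lyapunov exponents and foliations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{26} (2009), 689--704.

\bibitem[Wi]{Wi} A. Wilkinson, \emph{Stable ergodicity of the time-one map of a geodesic flow}, Ergodic Theory Dynam. Systems \textbf{18} (1998), 1545--1587.

\end{thebibliography}
\end{document}
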